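\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
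\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Quasipolynomial bounds for invariant equations in squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1,\dots,\lambda_s$ be non-zero integers with sum zero. For $s \geq 5$ and $N$ large, we solve $\lambda_1 n_1^2 + \dots + \lambda_s n_s^2 = 0$ in distinct elements of any subset of $[N]$ of density $\exp(-(\log N)^{c})$, where $c>0$ is absolute. For $s \geq 7$, under the necessary sign conditions, the solution may be required to satisfy $\lambda_1 n_1 + \dots + \lambda_s n_s = 0$ as well. This strengthens theorems of Henriot and of Browning and Prendiville.
\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda_1,\dots,\lambda_s$ be non-zero integers with sum zero. We ask how dense a subset of $[N]$ can be if it contains no non-trivial solution to the equation
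\begin{equation}\label{eq:single}
\lambda_1 n_1^2 + \dots + \lambda_s n_s^2 = 0,
\end{equation}
or to the system
\begin{equation}\label{eq:system}
\lambda_1 n_1 + \dots + \lambda_s n_s = \lambda_1 n_1^2 + \dots + \lambda_s n_s^2 = 0.
\end{equation}
Here non-trivial means that the $n_i$ are distinct. For the linear equation alone the question goes back to Roth~\cite{Roth}. By the work of Schoen and Sisask~\cite{SS} and of Kelley and Meka~\cite{KM}, a density of the form $\exp(-(\log N)^c)$ is then enough, and Behrend's construction~\cite{Behrend} shows that this shape is correct in general.

The system~\eqref{eq:system} is invariant under translations and dilations, which makes it accessible to density increment arguments. Smith~\cite{Smith} and Keil~\cite{Keil} obtained doubly logarithmic bounds in this way, and Henriot~\cite{Henriot} removed one logarithm.

\begin{theoremintro}[Henriot]
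Let $s \geq 7$, and suppose that at least two of the $\lambda_i$ are positive and at least two are negative. Then every subset of $[N]$ of density at least $2(\log N)^{-c}$ contains a non-trivial solution to~\eqref{eq:system}, where $c>0$ depends on $s$ and the $\lambda_i$.
\end{theoremintro}

Henriot suggested that Behrend-type bounds should hold for large $s$. Two later results bear on this. Chow, Prendiville and Vazquez~\cite{CPV} proved that a set of fixed density $\delta$ contains $\gg_\delta N^{s-3}$ solutions. A recent preprint of OpenAI~\cite{OpenAI} gives quasipolynomial bounds in Szemer\'edi's theorem. Applied to a progression long enough to contain one fixed solution of~\eqref{eq:system}, it yields a bound $\exp(-(\log N)^{c})$, with an exponent $c$ that depends on the length of that progression and hence on the coefficients. We obtain an absolute exponent, together with nearly the expected number of solutions. Our proof does not use~\cite{OpenAI}.

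\begin{theoremintro}\label{thm:system}
Let $s \geq 7$, and suppose that at least two of the $\lambda_i$ are positive and at least two are negative. Let $N$ be large in terms of the $\lambda_i$, and let $A \subset [N]$ have density
\begin{equation}\label{eq:density}
\delta \geq \exp\big(-(\log N)^{c_0}\big), \qquad c_0 = 10^{-6}.
\end{equation}
Then $A$ contains at least $N^{s-3} e^{-\sqrt{\log N}}$ non-trivial solutions to~\eqref{eq:system}.
\end{theoremintro}

For the single equation~\eqref{eq:single} one would like to drop the sign conditions and to use fewer variables. When only one coefficient is negative,~\eqref{eq:system} has only constant solutions, so neither Theorem~\ref{thm:system} nor Szemer\'edi's theorem is of any help. Browning and Prendiville~\cite{BP} treated every $s \geq 5$ by transference, for densities of the form $(\log\log\log N)^{-c}$. Their transference step has since been refined (see the account in~\cite{CPV}), but we know of no bound beyond iterated logarithms. Our method covers their whole range.

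\begin{theoremintro}\label{thm:single}
Let $s \geq 5$, let $N$ be large in terms of the $\lambda_i$, and let $A \subset [N]$ have density $\delta$ satisfying~\eqref{eq:density}. Then $A$ contains at least $N^{s-2} e^{-\sqrt{\log N}}$ non-trivial solutions to~\eqref{eq:single}.
\end{theoremintro}

Neither theorem can hold with an exponent $c_0 > 1/2$. For~\eqref{eq:system} this follows, for most coefficients, from a construction of Shapira~\cite{Shapira}. For~\eqref{eq:single} with one negative coefficient, take a Behrend set $S \subset [N^2]$ with no non-constant solution to $\sum \lambda_i x_i = 0$. By averaging over $|u| \leq N^2$, one of the sets $\{ n \in [N] : n^2 + u \in S\}$ has density $e^{-O(\sqrt{\log N})}$. Our bounds therefore have the right shape. We do not determine the optimal exponent, and we have made no effort to optimize $c_0$.

The proof builds on the sifting and unbalancing arguments of Kelley and Meka~\cite{KM}, in the setting of Bohr sets~\cite{Bourgain99,BS}, and on the almost-periodicity method of Croot and Sisask~\cite{CS} as developed by Sanders~\cite{Sanders}. We sift the grid norms of~\cite{KLM}. To do so inside a sparse set we use densification in the spirit of Conlon, Fox and Zhao~\cite{CFZ}; a related relative sifting theorem appears in~\cite{JLLOS}. To reach the endpoints $s=5$ and $s=7$ we need global hypercontractivity~\cite{KLLM,KLMa}, whose relevance to problems about squares was discovered by Green and Sawhney~\cite{GS}. The splitting of a count of solutions into local factors and a factor on a torus is also the theme of~\cite{CPV}.

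\section{Notation}\label{sec:notation}

We prove both theorems at once. In \emph{Case I} we study~\eqref{eq:single} and set $t=2$. In \emph{Case II} we study~\eqref{eq:system} and set $t=3$. In both cases $s \geq 2t+1$, and we put $k = t-1$. The constants $c$, $C$ and all implied constants may depend on $s$ and the $\lambda_i$, and $N$ is large. We fix
\begin{gather*}
L = \lceil (\log N)^{c_0} \rceil, \qquad D = L^{200}, \qquad R = D^5, \qquad \eps_0 = L^{-10}, \qquad \eta = e^{-2L}, \\
Q = e^{R^2}, \qquad E = e^{R^{40}}, \qquad Q_1 = e^{R^{50}}, \qquad Q_2 = e^{R^{51}}.
\end{gather*}
Thus $\log N \geq R^{900}$, $(\log N)^{O(1)} \leq e^L$ and $(\log\log N)^{O(1)} \leq L$.

For $z \in \T^d$ we let $\|z\|$ be the largest distance of a coordinate to $\Z$, and $U^\rho$ denotes the closed $\rho$-neighbourhood of $U \subset \T^d$. For functions on $\Z^k$ we write $\wh{h}(\xi) = \sum_x h(x) e(\xi \cdot x)$, $\wt{h}(x) = h(-x)$ and $\langle h,\phi\rangle = \sum_x h(x)\phi(x)$. The uniform probability measure on a finite set $B$ is $\mu_B$. A starred sum runs over $a \in (\Z/q\Z)^k$ with $\gcd(a,q)=1$. We say that $h$ is positive definite if $\wh h \geq 0$. We often use the \emph{majorant property}: if $|\wh{h}| \leq \wh{h'}$, then $|\wh{h^j}| \leq \wh{h'^j}$ for every $j \geq 1$, and $\|h\|_{\ell^j} \leq \|h'\|_{\ell^j}$ for even $j$.

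\section{Outline and organization of the paper}

Henriot linearizes quadratic phases at every step of his iteration, which replaces $N$ by a small power of $N$. To avoid this loss we iterate on quadratic Bohr sets (Section~\ref{sec:iter}). After the exponential sum estimates of Section~\ref{sec:prep}, we arrange in Section~\ref{sec:local} that the frequencies of the current Bohr set are irrational. The set $A$ then gives measures $f_i$ on $\Z^k$, with majorants $\nu_i$, and we must compare $\int \prod \wh{f_i}$ with $\int \prod \wh{\nu_i}$. By H\"older's inequality the main task is to control $\int |\wh g|^2 |\wh f|$, where $g$ is a convolution of $t$ of these measures and $f$ is one more.

There are two difficulties. First, $g$ is very sparse in the linear Bohr set that supports it, and the ranks would grow exponentially if they depended on this sparsity. In Section~\ref{sec:model} we show that the majorant of $g$ is close in Fourier space to a function with small moments. In Section~\ref{sec:sift} we deduce a sifting theorem in which the rank grows by only $L^{O(1)}$.

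Second, the remaining measure $f$ is biased modulo every prime, its majorant having Fourier coefficients of size $q^{-1/2}$ at rationals of denominator $q$. There are too many such $q$ to treat them one at a time. We treat them together in Section~\ref{sec:level}, through a hypercontractive inequality. Section~\ref{sec:pieces} combines these estimates.

\section{The density increment iteration}\label{sec:iter}

To a progression $P = \{ n_0 + qm : 0 \leq m < M\} \subset [N]$ we attach a curve $\gamma = \gamma_P$ in $\Z^k$, regarded as a function of either $m$ or $n = n_0+qm$, and side lengths $X_1,\dots,X_k$ with product $X$.
\begin{itemize}
\item In Case I, $\gamma(m) = u_2m^2+u_1m$ with $(u_2,u_1) = (q,2n_0)/\gcd(q,2n_0)$, and $X_1 = \gamma(M)$.
\item In Case II, $\gamma(m) = (m,m^2)$ and $(X_1,X_2) = (M,M^2)$.
\end{itemize}
We have $M^t \leq X \leq 4NM^{t-1}$. Since the $\lambda_i$ sum to zero, a tuple in $P^s$ is a solution exactly when $\sum \lambda_i \gamma(m_i) = 0$. On a subprogression $P'$ we have
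\begin{equation}\label{eq:sub}
\gamma_P(n) = x_0 + \mathsf{L}\gamma_{P'}(n) \qquad (n \in P')
\end{equation}
for some $x_0 \in \Z^k$ and some integer matrix $\mathsf L$.

A \emph{cell of level $I$} consists of a progression $P \subset [N]$ with $|P| \geq Ne^{-IR^{53}}$, a homomorphism $\theta : \Z^k \to \T^d$ with $1 \leq d \leq ID$, and a set $U \subset \T^d$. We say that $A$ has \emph{density above $\alpha$} on this cell if
\begin{equation}\label{eq:cell}
\#\{ n \in A \cap P : \theta\gamma_P(n) \in U \} > \alpha\, \#\{ n \in P : \theta\gamma_P(n) \in U^{\rho} \}, \qquad \rho = e^{-2ID}.
\end{equation}

\begin{proposition}\label{prop:main}
Let $I \leq L^{12}$ and $\alpha \geq e^{-L}/2$. Suppose that $A$ has density above $\alpha$ on some cell of level $I$, but has density above $(1+\eps_0)\alpha$ on no cell of level $I+1$. Then $A$ contains at least $N^{s-t}e^{-R^{55}}$ solutions.
\end{proposition}

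\begin{proof}[Proof of Theorems~\ref{thm:system} and~\ref{thm:single}]
The set $A$ has density above $e^{-L}/2$ on the cell of level $1$ given by $P=[N]$, $\theta = 0$ and $U = \T$. As~\eqref{eq:cell} forces $\alpha<1$, the hypotheses of Proposition~\ref{prop:main} hold at some level $I \leq L^{12}$. Note that $R^{55} \leq (\log N)^{1/10}$.

It remains to discard the solutions with two equal variables. Write their number as an integral of exponential sums, bound the sum over the repeated variable by $N$, and apply H\"older's inequality and~\eqref{eq:moment} below to the other $s-2 \geq 2t-1$ sums. This gives $O(N^{s-t-1/2}\log N)$ such solutions.
\end{proof}

\section{Analytic preparation}\label{sec:prep}

In this section $P$ is any progression of length $M \geq Ne^{-R^{54}}$, and the estimates are uniform in $P$. For an integer $0<|\lambda| \ll 1$, let $\nu^\lambda$ be the law of $\lambda\gamma(m)$ for $m$ uniform in $[0,M)$. Let $\fM(K)$ be the set of $a/q+\zeta \in \T^k$ with $\gcd(a,q)=1$, $q \leq K$ and $|\zeta_l| \leq K/X_l$ for all $l$. Put $S_\lambda(a/q) = \E_{m \bmod q}\, e(\lambda a \cdot \gamma(m)/q)$.

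\begin{lemma}\label{lem:weyl}
Let $1 \leq K \leq M^{1/200}$. Outside $\fM(K)$ we have $\wh{\nu^\lambda} \ll K^{-c}$. On $\fM(2K)$ we have
\[
\wh{\nu^\lambda}(a/q+\zeta) = S_\lambda(a/q)\wh{\nu^\lambda}(\zeta) + O(K^2/M),
\]
with $S_\lambda(a/q) \ll q^{-1/2}$ and $\wh{\nu^\lambda}(\zeta) \ll (1+\max_l X_l|\zeta_l|)^{-1/2}$. Moreover
\begin{equation}\label{eq:moment}
\int_{\T^k} |\wh{\nu^\lambda}|^{2t} \ll M^{-t}\log N.
\end{equation}
\end{lemma}

\begin{proof}
The major arc statements are the classical estimates for quadratic Gauss sums and integrals; in Case I they use $\gcd(u_1,u_2)=1$. For the rest we may take $\lambda=1$. Weyl's inequality~\cite[Proposition~4.3]{GT} states that if $|\E_{m<M}\, e(\alpha_1m+\alpha_2m^2)| \geq CK^{-c}$, then some $q \leq K/2$ has $\|q\alpha_j\| \leq K/(2M^j)$ for $j=1,2$. This settles the first claim in Case II. In Case I it gives $qu_j\xi = b_j + e_j$ with $b_j \in \Z$ and $|e_j| \leq K/(2M^j)$. The integer $u_1b_2-u_2b_1 = u_2e_1-u_1e_2$ is $O(KN/M^2)$, so it vanishes. Hence $b_j = bu_j$ for an integer $b$, and $|q\xi - b| \leq K/X$.

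In Case II,~\eqref{eq:moment} is the known sixth moment bound~\cite[Proposition~7.1]{Henriot}. In Case I we must count the solutions to $x(u_2y+u_1) = x'(u_2y'+u_1)$ with $|x|,|x'| < M$ and $0 \leq y,y' < 2M$. There are $O(M^2)$ with $xx'=0$. Any other pair $(x,x')$ gives $O(M\gcd(x,x')/\max(|x|,|x'|))$ solutions, for a total of $O(M^2\log M)$.
\end{proof}

In Case I the ratio $X/M^2$ can be large, and we need estimates that do not involve it. They come from the next lemma.

\begin{lemma}\label{lem:Omega}
In Case I there is a non-negative positive definite function $\Omega$ on $\Z$ such that $|\wh{\nu^\lambda}|^2 \ll \wh\Omega + M^{-c}$ and, for $1 \leq j \leq 128$,
\[
X^{j-1}\wh{\Omega^j}(\xi) \leq (\log N)^{O(1)} \times
\begin{cases} 1 & \text{for all } \xi, \\ Q_2^{-1/2} & \text{for } \xi \notin \fM(Q_2). \end{cases}
\]
\end{lemma}

\begin{proof}
Let $K = M^{1/200}$ and
\[
\Omega(x) = X^{-1}\sum_{q \leq K}\ \sum_{1 \leq 2^i \leq 2K} 1_{q \mid x}\,(1-2^{i+3}|x|/X)_+ .
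\]
Each term is positive definite, with transform $\gg 1/(2^iq)$ at $a/q+\zeta$ when $|\zeta| \leq 2^i/X$. So the first claim follows from Lemma~\ref{lem:weyl}. Expanding $\Omega^j$ and summing by parts, we get
\[
X^{j-1}\wh{\Omega^j}(\xi) \ll (\log N)^j \sum_{l \leq K^j} d(l)^j \min\Big(\frac1l, \frac{1}{X\|l\xi\|}\Big),
\]
where $d$ is the divisor function and $l$ is the least common multiple of the moduli. This is $(\log N)^{O(1)}$, and the $l$ with $\|l\xi\| > lQ_2/X$ contribute $(\log N)^{O(1)}/Q_2$. Since $2K^{2j}Q_2 < X$, the remaining $l$ are multiples of the denominator $l_0$ of a single fraction within $Q_2/X$ of $\xi$. They contribute $d(l_0)^jl_0^{-1}(\log N)^{O(1)}$, and $l_0 > Q_2$ when $\xi \notin \fM(Q_2)$.
\end{proof}

\begin{lemma}\label{lem:restr}
If $|h| \leq \nu^\lambda$, then $X\int |\wh h|^{2t+1/2} \leq e^L$.
\end{lemma}

\begin{proof}
We have $\int|\wh h|^{2t} \leq \int |\wh{\nu^\lambda}|^{2t}$, so Case II follows from~\eqref{eq:moment}. In Case I the same bound handles the set where $|\wh h| \leq M^{-c'}$, for any fixed $c'>0$. For the rest we use Bourgain's large values argument~\cite{Bourgain89}. Let $\cU = \{|\wh h| > u\}$ with $u \geq M^{-c'}$. Duality and two applications of Cauchy--Schwarz give
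\[
u^4|\cU|^2 \leq \iint_{\cU^2} |\wh{\nu^\lambda}(\xi-\xi')|^2 \ll \sum_x \Omega(x)\Big|\int_{\cU} e(\xi x)\,d\xi\Big|^2 + M^{-c}|\cU|^2 .
\]
The last term is negligible if $c'$ is small. By H\"older and Hausdorff--Young, the sum is at most $\|\Omega\|_{\ell^{32}}|\cU|^{33/32}$. Lemma~\ref{lem:Omega} now gives $X|\cU| \leq u^{-4.2}(\log N)^{O(1)}$, and we integrate over $u$.
\end{proof}

Our counting operator is $T(h_1,\dots,h_s) = h_1 * \dots * h_s(0) = \int \prod_i \wh{h_i}$.

\begin{lemma}\label{lem:count}
We have $T(\nu^{\lambda_1},\dots,\nu^{\lambda_s}) \gg 1/X$.
\end{lemma}

\begin{proof}
In Case II this says that~\eqref{eq:system} has $\gg M^{s-3}$ solutions in $[M]$, which is due to Smith and Keil~\cite[Proposition~7.1]{Keil}. The sign conditions are used only here.

In Case I, the frequencies outside $\fM(Q)$ contribute $o(1/X)$ by Lemmas~\ref{lem:weyl} and~\ref{lem:restr}. The usual major arc computation then gives $XT = \sigma_\infty\prod_p\sigma_p + o(1)$, with $\sigma_p = 1+O(p^{-3/2})$. Each factor is the density at $0$ of $\sum\lambda_iU_i$, where the $U_i$ are independent copies of $\gamma(Mx)/X$ with $x$ uniform in $[0,1]$, or of $\gamma(x)$ with $x$ uniform in $\Z_p$. The real variable has density at least $1/2$ on $[0,1]$, so $\sigma_\infty \gg 1$ because $\sum\lambda_i=0$. Since $\gcd(u_1,u_2)=1$, some $m_0 \in \{0,1\}$ has $p^2 \nmid \gamma'(m_0)$. By Hensel's lemma the $p$-adic variable has density at least $1$ on $\gamma(m_0)+p^3\Z_p$, whence $\sigma_p \geq p^{-3s}$.
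\end{proof}

\section{Factorization and localization}\label{sec:local}

From now on we assume the hypotheses of Proposition~\ref{prop:main}. Denote the given cell by $(P_0,\theta_0,U_0)$ and put $\rho_0 = e^{-2ID}$. We begin with a factorization in the style of~\cite{GT}. A \emph{subtorus} is a closed connected subgroup. If $\theta : \Z^k \to \HH$ is a homomorphism and $\chi$ is a character of $\HH$, then $\chi\theta \in \T^k$ denotes the frequency of $x \mapsto \chi(\theta x)$.

\begin{lemma}\label{lem:factor}
Let $\theta_1 : \Z^k \to \T^d$ be a homomorphism with $d \leq D^2$. Then $P_0$ can be partitioned into progressions $P$ with $|P| \geq |P_0|e^{-R^{52}}$, each equipped with a subtorus $\HH \leq \T^d$, a homomorphism $\theta : \Z^k \to \HH$ and a point $z_P \in \T^d$, such that
\begin{enumerate}
\item $\|\theta_1\gamma_{P_0}(n) - z_P - \theta\gamma_P(n)\| \leq e^{-R}$ for all $n \in P$;
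\item $\chi\theta \notin \fM(Q_2)$ whenever $\chi$ is a non-trivial character of $\HH$ induced by a vector of $\Z^d$ with entries at most $e^R$ in size.
\end{enumerate}
The major arcs in \textup{(2)} are those attached to $P$.
\end{lemma}

\begin{proof}
We iterate, starting from $\HH = \T^d$. At each stage $\HH$ is the image of $\ker\mathsf K \subset \R^d$, where $\mathsf K$ is an integer matrix with independent rows and entries at most $e^R$ in size. If (2) fails on the current progression $P$, append the offending vector to $\mathsf K$; it is independent of the earlier rows. Let $v_l \in \R^d$ lift the image under $\theta$ of the $l$-th basis vector. Then $\mathsf Kv_l = b_l/q+\zeta_l$, with $b_l$ integral, $q \leq Q_2$ and $|\zeta_l| \leq Q_2/X_l$. Subtracting $\mathsf K^T(\mathsf K\mathsf K^T)^{-1}(b_l/q+\zeta_l)$ from $v_l$, we write $\theta$ as a sum of three homomorphisms. The first takes values in the new subtorus. The second is killed by $r = q\det(\mathsf K\mathsf K^T) \leq Q_2^2$. The third has size at most $Q_2^2/X_l$ on the $l$-th basis vector.

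Partition $[0,M)$ into progressions of difference $r$ and length $\asymp MQ_2^{-5}$. Along $\gamma_P$, on each of them, the second homomorphism is constant and the third varies by $O(1/Q_2)$. We rewrite the first by means of~\eqref{eq:sub}. The process stops after at most $d$ steps.
\end{proof}

Let $\Lambda = \lambda_1\cdots\lambda_s$, choose $\theta_1$ with $\Lambda\theta_1 = \theta_0$, and apply the lemma. The inequality~\eqref{eq:cell} persists on one of the pieces. We fix this piece $P$, together with its data $M$, $\gamma$, $X$, $\HH$ and $\theta$. With $U = (U_0-\Lambda z_P)^{\rho_0/4}$ we have
\begin{equation}\label{eq:cell2}
\#\{ n \in A \cap P : \Lambda\theta\gamma(n) \in U\} > \alpha\,\#\{ n \in P : \Lambda\theta\gamma(n) \in U^{\rho_0/2}\}.
\end{equation}
We refer to property (2) as \emph{irrationality}.

A \emph{Bohr set} of rank $d'$, modulus $r$, width $\sigma$ and radius $\rho$ is a set
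\[
B = \{ x \in r\Z^k : |x_l| \leq \sigma X_l \text{ for all } l,\ \|\theta'x\| \leq \rho\},
\]
where $\theta' : \Z^k \to \T^{d'}$ is a homomorphism. Its dilate $B_u$ has width $u\sigma$ and radius $u\rho$, and we write $B^+ = B_{1+\eta}$. It is \emph{regular} if $|B_{1+u}| = (1+O(d'|u|))|B|$ for $|u| \leq c/d'$. In the same way, let $\beta(\rho)$ be the Haar measure of the ball of radius $\rho$ in $\HH$, and call $\rho$ regular if the analogous estimate holds for $\beta$. Doubling multiplies these volumes by at most $e^{O(d')}$, so Bourgain's argument~\cite[Lemma~4.25]{TV} provides a regular dilate with $u \in [1/2,1]$ in both settings. If $B$ is regular and $|\wh{\mu_B}(\xi)| \geq 1/2$, then $\|\xi\cdot x\| \ll d'u$ for all $x \in B_u$. All our ranks are at most $D^2$ and all our radii at least $e^{-4D^2}$, so the pigeonhole principle gives $\beta(\rho) \geq e^{-R}$ and $|B| \geq e^{-R}(\sigma/r)^kX$.

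Convolving an interval with a high power of the Fej\'er kernel in each coordinate, we obtain for any $\rho$ a trigonometric polynomial $w$ on $\T^d$, of degree at most $e^L/(\eta\rho)$ in each variable, such that
\begin{equation}\label{eq:trig}
1_{\|z\| \leq \rho} \leq w(z) \leq 1_{\|z\| \leq (1+\eta)\rho} + N^{-1}.
\end{equation}
It has at most $e^R$ terms.

\begin{lemma}\label{lem:equi}
Let $\rho \geq e^{-2D^2}$ be regular and let $z \in \HH$. The set of $x$ with $\|\theta x-z\| \leq (1+O(\eta))\rho$ has measure $(1+O(e^{-L}))\beta(\rho)$ for $\nu^\lambda$. The same holds for the uniform measure on $\{x \equiv x_0 \bmod r : |x_l| \leq \sigma X_l\}$, provided that $r \leq E$ and $E^{-1} \leq \sigma \ll 1$.
\end{lemma}

\begin{proof}
Bound the indicator function above and below using~\eqref{eq:trig}. By irrationality, each non-trivial character of $\HH$ that occurs has average $O(Q_2^{-c})$. This follows from Lemma~\ref{lem:weyl} for the first measure, and by summing a geometric series for the second.
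\end{proof}

Choose regular radii $\rho_1=\rho_2 \asymp \eta\rho_0$ and $\rho_3=\dots=\rho_s \asymp \eta^2\rho_0$, and put $\beta_i = \beta(\rho_i)$. Given $z \in \HH$, let $w_i$ be $\beta_i^{-1}$ times the polynomial~\eqref{eq:trig} of radius $(1+\eta)\rho_i$, translated to have centre $\lambda_iz$ and restricted to $\HH$. Define measures on $\Z^k$ by
\[
f_i = \frac{1}{\alpha\beta_iM}\sum_{\substack{n \in A \cap P \\ \|\lambda_i(\theta\gamma(n)-z)\| \leq \rho_i}} 1_{\{\lambda_i\gamma(n)\}}, \qquad \nu_i(x) = \nu^{\lambda_i}(x)\,w_i(\theta x).
\]
Then $f_i \leq 2e^L\nu_i$, and $\nu_i$ has mass $1+O(e^{-L})$.

A Bohr set is \emph{admissible} if it is regular, if $\theta'$ is obtained by appending at most $D$ coordinates to $\theta$, and if
\[
e^{-D}\rho_0 \leq \rho \leq \rho_3, \qquad r \leq E, \qquad E^{-1} \leq \sigma \leq 1.
\]

\begin{lemma}\label{lem:spread}
There is a choice of $z$ for which every $f_i$ has mass $1+O(\eps_0)$ and
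\begin{equation}\label{eq:spread}
f_i * 1_B \leq (1+\eps_0)\,\nu_i * 1_{B^+}
\end{equation}
whenever $B$ is the dilate of an admissible Bohr set by a factor in $[\eta^2,1]$.
\end{lemma}

\begin{proof}
We first prove~\eqref{eq:spread} for every $z$. Fix a point $x$ where the left side is non-zero. The $m \in [0,M)$ with $|x_l-\lambda_i\gamma_l(m)| \leq (1+\eta)\sigma X_l$ for all $l$ form an interval of length $\gg \eta\sigma M$. Those that also satisfy $\lambda_i\gamma(m) \equiv x \bmod r$ form a disjoint union of progressions of length at least $Me^{-R^{41}}$. On each of these, the two conditions $\|\lambda_i(\theta\gamma-z)\| \leq \rho_i$ and $\|\theta'(x-\lambda_i\gamma)\| \leq \rho$ concern only $\lambda_i\theta'\gamma$. By~\eqref{eq:sub} they define a cell of level $I+1$. Since $e^{-2D}\rho_0 \leq \eta\min(\rho,\rho_i)$, our hypothesis on such cells gives~\eqref{eq:spread}. Summing over $x$, we see that $f_i$ always has mass at most $1+O(\eps_0)$.

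Now let $\cZ = \{z \in \HH : \Lambda z \in U^{\rho_0/4}\}$. As $\HH$ is connected, the set of $z$ with $\|\lambda_i(\theta\gamma(n)-z)\| \leq \rho_i$ has measure $\beta_i$. It is contained in $\cZ$ if $\Lambda\theta\gamma(n) \in U$, and it is disjoint from $\cZ$ if $\Lambda\theta\gamma(n) \notin U^{\rho_0/2}$. By~\eqref{eq:cell2} and Lemma~\ref{lem:equi},
\[
\int_{\cZ}\|f_i\|_{\ell^1}\,dz > M^{-1}\#\{n \in P : \Lambda\theta\gamma(n) \in U^{\rho_0/2}\} \geq (1-O(e^{-L}))\,|\cZ|.
\]
Hence some $z$ has $\sum_i\|f_i\|_{\ell^1} \geq s-O(e^{-L})$, and the upper bounds finish the proof.
\end{proof}

We fix this $z$ for the rest of the paper.

\section{Models for the majorant}\label{sec:model}

Until the end of the proof of Proposition~\ref{prop:tail} we fix $i \in \{1,2\}$, $i' \geq 3$, $h \in \{f_i,\nu_i\}$ and $h' \in \{f_{i'},\nu_{i'}\}$. Write $\lambda = \lambda_i$ and $\lambda' = \lambda_{i'}$. Put $h \star h' = h*h'$ in Case I and $h \star h' = h*h'*\wt{h'}$ in Case II, so that $|\wh{h\star h'}| = |\wh h||\wh{h'}|^{t-1}$. With $g^+ = \nu_i\star\nu_{i'}$ we have $h\star h' \leq e^{4L}g^+$.

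Apart from a mass $e^{O(R)}/N$, the measure $h\star h'$ is supported on
\[
\cB_0 = \{x : |x_l| \leq CX_l,\ \|\theta x-z'\| \leq (1+C\eta)\rho_1\}
\]
for a suitable $z' \in \HH$. Let $B_{\max} = \{x : |x_l| \leq 2X_l,\ \|\theta x\| \leq 2\rho_3\}$. Define $\cB$ like $\cB_0$ but with a larger constant, so that $\cB_0 - B_{\max} \subset \cB$. By Lemma~\ref{lem:equi}, $Z := |\cB| \asymp \beta_1X$. We use the norms
\[
\|F\|_j = Z^{1-1/j}\|F\|_{\ell^j}, \qquad \text{so that} \qquad \|F\|_2^2 = Z\int|\wh F|^2.
\]
Finally we set $Y = E^{10}X/M^t$. By~\eqref{eq:moment} we have $\|g^+\|_2^2 \leq Y/E$.

\begin{proposition}\label{prop:model}
\textup{(a)} If $B$ is admissible and $1 \leq j \leq 32$, then $\|(h\star h')*\mu_B\|_j \leq L$.

\textup{(b)} There is a function $g^\sharp$ with $\|g^\sharp\|_{64} \leq e^L$ and $\|\wh{g^+}-\wh{g^\sharp}\|_\infty \leq Y^{-3R}$.
\end{proposition}

\begin{proof}
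\emph{An explicit model.} Let $\nu^\circ = \nu^\lambda\star\nu^{\lambda'}$, and let $\Psi = w_i\star w_{i'}$, where the convolutions are taken on $\HH$. Then $0 \leq \Psi \ll \beta_1^{-1}$ and $\int_\HH\Psi \ll 1$. Expand the weights in $g^+$ into characters. The terms in which all $t$ factors carry the same character add up to $\nu^\circ(x)\Psi(\theta x)$. Every other term has Fourier transform $O(Q_1^{-c})$, because by irrationality $\xi+\chi\theta$ and $\xi+\chi'\theta$ cannot both lie in $\fM(Q_1)$ when $\chi \neq \chi'$.

Let $S = S_\lambda S_{\lambda'}$ in Case I and $S = S_\lambda|S_{\lambda'}|^2$ in Case II, and put
\[
\fa_q(x) = \sideset{}{^*}\sum_a S(a/q)\,e(-a\cdot x/q).
\]
Define $J$ by $\wh J(\zeta) = \wh{\nu^\circ}(\zeta)\prod_l\varphi(X_l\zeta_l/Q_1)$, where $\varphi$ is a fixed smooth even bump equal to $1$ on $[-1,1]$ and supported on $[-2,2]$. For $\cQ \subset [1,Q_1]$ let
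\[
g_\cQ(x) = J(x)\,\Psi(\theta x)\sum_{q \in \cQ}\fa_q(x).
\]
By Lemma~\ref{lem:weyl} and the previous paragraph,
\begin{equation}\label{eq:approx}
\|\wh{g^+}-\wh{g_{[1,Q_1]}}\|_\infty \leq e^{O(R)}Q_1^{-c}.
\end{equation}
We claim that if $\cP$ is the set of primes dividing some element of $\cQ$, then
\begin{equation}\label{eq:euler}
\|g_\cQ\|_j \ll \prod_{p \in \cP}\big(1+O(1/p)\big) \qquad (j = 32,\ 64).
\end{equation}
The transform of $J^j$ is supported on $|\zeta_l| \leq 2jQ_1/X_l$, so irrationality gives the exact identity
\[
\sum_x g_\cQ(x)^j = \sum_xJ(x)^j \cdot \int_\HH\Psi^j \cdot \E\Big(\sum_{q\in\cQ}\fa_q\Big)^j,
\]
where the last mean is over a period. The middle factor is $O(\beta_1^{1-j})$.

The first factor is $O(X^{1-j})$. In Case I this follows from Hausdorff--Young, since $\wh J(\zeta) \ll (1+X|\zeta|)^{-1}$. In Case II, $\nu^\circ$ is the law of
\begin{equation}\label{eq:split}
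\big(\lambda m_1+\lambda'u,\ \lambda m_1^2+\lambda'u(2m_3+u)\big), \qquad u = m_2-m_3.
\end{equation}
Split it into pieces on which $|u| \asymp 2^{-b}M$, for $2^b \leq Q_1$, the last piece including all smaller $u$. The $b$-th piece has mass $O(2^{-b})$. Choosing $u$, $m_1$, $m_3$ in turn shows that it gives mass $O(Q_1^{-2})$ to every box with sides $X_l/Q_1$. Its contribution to $J$ thus has $\ell^1$ norm $O(2^{-b})$ and supremum $O(1/X)$, and we interpolate and sum over $b$.

For the third factor, note that $\fa_q$ is multiplicative in $q$, that $\E\fa_q^2 \ll q^{k-t} = 1/q$, and that $\fa_{p^b}$ has mean zero on each class modulo $p^{b-1}$. Also $\fa_{p^b} \ll b$ for $b \geq 1$. In Case I this is clear. In Case II, $\fa_{p^b}$ is the difference of the densities of~\eqref{eq:split} modulo $p^b$ and modulo $p^{b-1}$, and each $u$ allows $O(1)$ values of $m_1$ and $O(\gcd(u,p^b))$ values of $m_3$ modulo $p^b$. It follows that $\E\prod_{l\leq j}\fa_{p^{b_l}}$ vanishes if $b = \max b_l \geq 1$ is attained only once, and is $O(b^jp^{-b})$ otherwise. Expanding the $j$-th power now gives~\eqref{eq:euler}.

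\emph{Proof of \textup{(a)}.} By interpolation it suffices to show that the norm is $(\log\log N)^{O(1)}$ when $j=32$. Let $n = \lceil\log N\rceil$ and let $B' = B_u$ be regular, with $u \asymp \eta/n$ and $(n+3)u \leq \eta$. Then $\mu_B \leq 2\mu_{B^+}*\mu_{B'}^{*(n+3)}$. Applying~\eqref{eq:spread} for $B'$ to each of the $t$ factors, we are reduced to bounding $\|g^+*\mu_{B'}^{*n}\|_{32}$.

Let $B''$ be the set of $x \in B'_\eta$ with $\|\theta x\| \leq e^{-4D^2}$ and $|x_l| \leq Q_1^{-2}X_l$. It has density at least $Q_1^{-5}$ in the box $\{|x_l| \leq X_l\}$. Let $\cQ$ be the set of $q \leq Q_1$ for which some reduced fraction $a/q$ satisfies $\|a\cdot x/q\| \leq 1/10$ throughout $B''$. Select elements of $\cQ$ greedily, each having a prime factor that divides none of the earlier ones. Each new condition $\|a\cdot x/q\| \leq 1/10$ at least halves the density of the periodic set cut out so far. Since $Q_1^{20\log Q_1} \leq M$, the selection stops within $10\log Q_1$ steps. Hence $|\cP| \leq \log N$, and~\eqref{eq:euler} gives $\|g_\cQ\|_{32} \leq (\log\log N)^{O(1)}$.

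The transform of $g_{[1,Q_1]}-g_\cQ$ is supported on points $\xi = a/q+\zeta-\chi\theta$ with $q \notin \cQ$, $|\zeta_l| \leq 2Q_1/X_l$ and $\chi$ occurring in $\Psi$. At such a point $|\wh{\mu_{B'}}(\xi)| < 1/2$, for otherwise $\xi$, $\zeta$ and $\chi\theta$ would all be nearly trivial on $B''$, and $q$ would lie in $\cQ$. With~\eqref{eq:approx} we obtain
\[
|\wh{g^+}-\wh{g_\cQ}|\,|\wh{\mu_{B'}}|^n \leq e^{O(R)}Q_1^{-c}\,|\wh{\mu_{B'}}|^2.
\]
Since $Z\int|\wh{\mu_{B'}}|^2 = Z/|B'| \leq E^5$, Hausdorff--Young gives $\|(g^+-g_\cQ)*\mu_{B'}^{*n}\|_{32} \leq 1$.

\emph{Proof of \textup{(b)}.} In Case II we have $Y = E^{10}$, and $g^\sharp = g_{[1,Q_1]}$ works by~\eqref{eq:approx} and~\eqref{eq:euler}.

In Case I we need greater precision. Write $w_i = \sum c_\chi\chi$ and $w_{i'} = \sum c'_\chi\chi$. Define $\tau_{\chi,\chi'}$ by letting its transform be $\wh{\nu^\lambda}(\xi+\chi\theta)\,\wh{\nu^{\lambda'}}(\xi+\chi'\theta)$ where both factors exceed $M^{-c'}$ in modulus, and $0$ elsewhere. Put $g^\sharp = \sum c_\chi c'_{\chi'}\tau_{\chi,\chi'}$. The Fourier error is at most $e^{O(R)}M^{-c'} \leq Y^{-3R}$, because $Y \leq e^{2R^{54}}$. If $c'$ is small, Lemma~\ref{lem:Omega} gives
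\[
|\wh{\tau_{\chi,\chi'}}(\xi)|^2 \ll \wh\Omega(\xi+\chi\theta)\,\wh\Omega(\xi+\chi'\theta).
\]
By the majorant property, $\|\tau_{\chi,\chi'}\|_{128} \leq (\log N)^{O(1)}$. When $\chi \neq \chi'$, Parseval's identity, irrationality and Lemma~\ref{lem:Omega} give
\[
\|\tau_{\chi,\chi'}\|_2^2 \ll X\,\wh{\Omega^2}(\chi\theta-\chi'\theta) \leq Q_2^{-1/3}.
\]
By interpolation these terms contribute at most $1$ to $\|g^\sharp\|_{64}$. The terms with $\chi=\chi'$ add up to $\tau(x)\Psi(\theta x)$, where $\tau$ is real and $|\wh\tau| \ll \wh\Omega$. Expanding $\Psi^{64}$ into characters and using Lemma~\ref{lem:Omega} once more,
\[
\sum_x\tau(x)^{64}\Psi(\theta x)^{64} \leq X^{-63}(\log N)^{O(1)}\Big(\int_\HH\Psi^{64}+e^{O(R)}Q_2^{-1/2}\Big) \leq Z^{-63}(\log N)^{O(1)}. \qedhere
\]
\end{proof}

Let $g$ be the restriction of $h\star h'$ to the set of $x \in \cB_0$ at which $Z\,(h\star h')(x) \leq Y$. The discarded mass is at most $e^{8L}\|g^+\|_2^2/Y+e^{O(R)}/N$, so
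\begin{equation}\label{eq:trunc}
|\wh h||\wh{h'}|^{t-1} \leq |\wh g|+E^{-1/2}.
\end{equation}
Part (a) of the proposition clearly holds for $g$ as well.

\section{Sifting inside a sparse majorant}\label{sec:sift}

For $\by \in \cB^n$ and $\bx \in (\Z^k)^j$ define
\[
F_\by(x) = \prod_{b=1}^n Zg(x+y_b), \qquad \cK_j(\bx) = Z^{j-1}\sum_{y\in\Z^k}\prod_{l=1}^jg(x_l+y).
\]
The kernel $\cK_j$ is invariant under diagonal translations, and
\begin{equation}\label{eq:sift}
\E_{\by}\prod_{l=1}^jF_\by(x_l) = \cK_j(\bx)^n \qquad (x_1,\dots,x_j \in B_{\max}).
\end{equation}
The functions $F_\by$ are sparse, but the next lemma shows that they behave like dense functions against a wide class of tests.

\begin{lemma}\label{lem:dense}
Let $n \leq L^{23}$, and let $B \subset B_{\max}$ have $|B| \geq Z/Y$. Suppose that $\psi_\by(x) = \sum_\iota\pi_\iota(\by)\phi_\iota(x)$ is non-negative, where $|\phi_\iota| \leq 1$ and $\sum_\iota\|\pi_\iota\|_\infty \leq Y^R$. Then
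\[
\E_\by\E_{x\in B}F_\by(x)\psi_\by(x) \leq e^{5Ln}\big(\E_\by\E_{x\in B}\,\psi_\by(x)^{64/63}\big)^{63/64}+Y^{-1}.
\]
\end{lemma}

\begin{proof}
Bound $g$ by $e^{4L}g^+$ in each of the $n$ factors, and then replace $g^+$ by $g^\sharp$ one factor at a time. By Parseval's identity and Proposition~\ref{prop:model}(b),
\[
\big|\E_{x\in B}\E_{y\in\cB}\,Z(g^+-g^\sharp)(x+y)\phi(x)\pi(y)\big| \leq Y^{-3R}(Z/|B|)^{1/2}\big(\E_B|\phi|^2\big)^{1/2}\|\pi\|_\infty
\]
for any $\phi$ and $\pi$. We absorb the other $n-1$ factors into $\phi$; each has mean square at most $Y$ in its own variable $y_b$. The total error is at most $ne^{4Ln}Y^{R+n-3R} \leq Y^{-1}$. We conclude by H\"older's inequality, since $\E_\by\prod_b|Zg^\sharp(x+y_b)|^{64} \leq e^{64Ln}$ for every $x$.
\end{proof}

\begin{proposition}\label{prop:sift}
Let $j \in \{2,32\}$, $L^{-20} \leq \eps \leq L^{-1}$ and $L/\eps \leq n \leq L^{23}$, and let $B$ be admissible. There is a regular Bohr set $B'$, obtained from $B$ by appending at most $L^{150}$ coordinates and dividing the width and radius by at most $e^{L^{150}}$, such that
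\[
\big(\E_{\bx\in B^j}\cK_j(\bx)^n\big)^{1/n} \leq \eps+(1+O(\eps))\,\|g*\mu_{B'}\|_j^j.
\]
\end{proposition}

\begin{proof}
Let $K$ be the left side. We may assume that $K \geq \eps$. The set
\[
S = \{\bx \in (\Z^k)^j : \cK_j(\bx) \geq (1-\eps)K\}
\]
is invariant under diagonal translations.

\emph{Step 1: sifting.} Put $\bar F_\by = \E_BF_\by$ and $\mu_\by = F_\by\mu_B/\bar F_\by$. By~\eqref{eq:sift},
\[
\E_\by\bar F_\by^j = K^n, \qquad \E_\by\bar F_\by^j\,\mu_\by^{\otimes j}(S^c) \leq (1-\eps)^nK^n \leq e^{-L}K^n.
\]
So the set $\cG$ of $\by$ with $\bar F_\by^j \geq K^n/4$ and $\mu_\by^{\otimes j}(S) \geq 1-\eps$ carries at least half of $\E_\by\bar F_\by^j$. Lemma~\ref{lem:dense} with $\psi_\by = \bar F_\by^{63}$ shows that $\E_\by\bar F_\by^{64} \leq e^{O(Ln)}$. By Cauchy--Schwarz, $\cG$ has density at least $e^{-O(Ln)}$. Note that $\bar F_\by \geq e^{-Ln}$ on $\cG$.

\emph{Step 2: densification.} We replace the $j$ copies of $\mu_\by$, one at a time, by uniform measures on dense subsets of $B$. Suppose that for all $\by$ in a set $\cG' \subset \cG$ of density at least $e^{-O(Ln)}$, the first $l-1$ copies have been replaced by uniform measures on sets of density at least $e^{-O(Ln)}$ in $B$, and that the resulting product gives $S$ mass at least $1-\eps'$, where $\eps' = 2^{l-1}\eps$. Let $\psi_\by(x)$ be the mass of $S$ when the $l$-th coordinate is set equal to $x$, and put $\psi_\by = 0$ off $\cG'$. By Jensen's inequality, $\langle\mu_\by,\psi_\by^v\rangle \geq (1-\eps')^v$ on $\cG'$ for every integer $v \geq 1$.

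The function $\psi_\by^v$ is a combination of products of $v$ sections of $1_S$, and these products do not depend on $\by$. Each measure involved is at most $e^{O(Ln)}Y^n\mu_B$. Hence Lemma~\ref{lem:dense} applies to $\psi_\by^v$ when $v \ll Ln/\eps$, and it gives
\[
\E_\by\E_B\,\psi_\by^{2v} \geq e^{-O(Ln)}(1-\eps')^{2v},
\]
with an implied constant independent of $v$. Take $v = \lceil CLn/\eps'\rceil$ with $C$ large. Then the points where $\psi_\by < 1-2\eps'$ contribute at most half of this lower bound. So for a set of $\by$ of density at least $e^{-O(Ln)}$, the set $\{x \in B : \psi_\by(x) \geq 1-2\eps'\}$ has density at least $e^{-O(Ln)}$ in $B$. This completes the induction.

We end with sets $A_1,\dots,A_j \subset B$ of density at least $e^{-H}$, where $H \asymp Ln$ is an even integer, such that $\mu_{A_1}\otimes\dots\otimes\mu_{A_j}(S) \geq 1-O(\eps)$.

\emph{Step 3: almost-periodicity.} Let $B_u$ be regular with $u \asymp \eta$, and let $B^* = B_{1+10Hu}$, so that $|B^*| \leq 2|B|$. We shall replace each $\mu_{A_l}$ in turn by a measure $\mu_{A_l}*\tau*\mu_{B'_l}$, changing the mass of $S$ by $O(\eps)$. Here $\tau$ is a probability measure on $B_{2Hu}$, and $B'_l \subset B_u$ is a Bohr set as in the statement. We describe the step for the first coordinate. Of the product $\mu'$ of the other measures we use only that each factor is supported on $B_{1+3Hu}$ and bounded by $e^H/|B|$, so the same argument applies to each later coordinate.

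Put $\phi(\bx') = \E_{a\in A_1}1_S(a,\bx')$. For $\ba \in (\Z^k)^m$ let $\phi_\ba(\bx') = \E_{b\leq m}1_S(a_b,\bx')$, where $m = \lceil CH^3/\eps^2\rceil$. Call $\ba$ \emph{good} if $\phi_\ba-\phi$ has norm at most $\eps/H$ in $L^H$ of the uniform measure on $(B^*)^{j-1}$. By the Marcinkiewicz--Zygmund inequality, at least half of the tuples in $A_1^m$ are good. Averaging over $(B^*)^m$, we find $\ba$ such that
\[
\cT = \{x \in B_u : \ba+(x,\dots,x) \text{ is good}\}
\]
has density at least $e^{-H'}$ in $B_u$, where $H' \asymp Hm$ and $H' \leq L^{140}$.

Let $\Gamma(x)$ be the mass of $S$ when $\mu_{A_1}$ is translated by $x$. By diagonal invariance, $\Gamma(x) = \E_{\bx'\sim\mu'}\phi(\bx'-x)$ and $\phi_{\ba+x'}(\bx') = \phi_\ba(\bx'-x')$, where points of $\Z^k$ act diagonally. For $x \in B_{3Hu}$ and $x' \in \cT$, H\"older's inequality therefore gives
\[
\Gamma(x-x') = \E_{\bx'\sim\mu'}\phi_\ba(\bx'-x)+O(\eps/H).
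\]
The main term does not depend on $x'$. By telescoping, $\Gamma(x) = \Gamma(0)+O(\eps)$ whenever $x$ is a sum of $H$ elements of $\cT-\cT$.

We next prove a form of Chang's lemma~\cite{Chang}. Start with $V = \mu_{B_u}$, and let $\tau_0$ denote the normalized restriction of $V$ to $\cT$. Suppose that some $\xi$ has $|\wh{\tau_0}(\xi)| \geq 1/2$ and $|\wh V(\xi)| < 1/4$. Then multiply $V$ by $1+\frac12\cos(2\pi\xi\cdot x+\vartheta)$, for a suitable $\vartheta$, and renormalize. This increases $V(\cT)$ by a factor at least $10/9$, so the process stops after $O(H')$ steps. Append the chosen frequencies to $B_u$, and let $B'_1$ be a regular dilate of the result by a factor $\asymp e^{-CH'}$. Translation by an element of $B'_1$ changes the final $V$ by at most $e^{-H}/4$ in $\ell^1$. Hence $|\wh{\tau_0}(\xi)| \geq 1/2$ implies $|\wh V(\xi)| \geq 1/4$, which implies $|1-\wh{\mu_{B'_1}}(\xi)| \leq e^{-H}$.

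Let $\tau = (\tau_0*\wt{\tau_0})^{*H}$. Then $\langle\Gamma,\tau\rangle = \Gamma(0)+O(\eps)$, and $|\wh\tau||1-\wh{\mu_{B'_1}}| \leq e^{-H}$ everywhere. On $B_{3Hu}$ the function $\Gamma$ agrees with $\wt{\mu_{A_1}}*\psi$, where $0 \leq \psi \leq 1_{B^*}$, and the transform of this convolution has $L^1$ norm at most $2e^{H/2}$. It follows that $\langle\Gamma,\tau*\mu_{B'_1}\rangle = \Gamma(0)+O(\eps)$, as required.

\emph{Step 4.} The final product measure gives $S$ mass $1-O(\eps)$, so the mean of $\cK_j$ against it is at least $(1-O(\eps))K$. By H\"older's and Young's inequalities, this mean is at most $\prod_l\|g*\mu_{B'_l}\|_j$. We take for $B'$ the set $B'_l$ giving the largest factor.
\end{proof}

\section{Summing over large denominators}\label{sec:level}

The next two lemmas are variants of the hypercontractive and level-$d$ inequalities of~\cite{KLLM,KLMa,GS}, and their proofs follow the same ideas. The second is arranged so that it applies to sparse functions. We write $\omega(q)$ for the number of prime factors of $q$, and means of periodic functions are taken over a period.

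\begin{lemma}\label{lem:hyper}
Let $\psi = \sum_q\psi_q$ be a finite sum over squarefree $q$, where $\psi_q$ is a real-valued combination of the characters $e(a\cdot x/q)$ with $\gcd(a,q)=1$. For every integer $v \geq 1$,
\[
\E\psi^{2v} \leq \sum_{q_0}\E_{x_0 \bmod q_0}\Big(\sum_{q \,:\, q_0\mid q}(16v^2)^{\omega(q)}\,\E_{x\equiv x_0 \bmod q_0}\psi_q(x)^2\Big)^v.
\]
\end{lemma}

\begin{proof}
Let $a$ be a vector and $G$ a random vector of mean zero in a real Hilbert space. Taylor's formula gives
\[
\E|a+G|^{2v} \leq |a|^{2v}+2v^2\,\E(|a|+|G|)^{2v-2}|G|^2.
\]
Splitting according to whether $|G| \leq |a|/2v$, we deduce that
\[
\E|a+G|^{2v} \leq \big(|a|^2+16v^2\,\E|G|^2\big)^v+\E|4vG|^{2v}.
\]
We now prove the lemma for Hilbert-valued functions, by induction on the number of primes involved. Fix one prime $p$, and write $\psi = a+G$, where $G = \sum_{p\mid q}\psi_q$. Apply the last inequality in the variable $x \bmod p$. The first term is $|(a,4vG)|^{2v}$, where $G$ is viewed as an element of an $L^2$ space over $x \bmod p$. The induction hypothesis for this function yields the terms with $p \nmid q_0$. The induction hypothesis for $4vG$, with $x \bmod p$ fixed, yields the terms with $p \mid q_0$.
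\end{proof}

For a function $F$ on $\Z^k$ we write $F_{q,x} = q^kF\,1_{x+q\Z^k}$.

\begin{lemma}\label{lem:level}
Let $v \geq 16$ be even, let $\cP$ be a set of primes exceeding $(8v)^{16}$, and let $\cQ$ be the set of squarefree $q \leq Q$ composed of primes in $\cP$. Let $F \geq 0$ be finitely supported on $\Z^k$, and put
\[
\Delta = \max_{q\in\cQ}\max_x q^{-1/8}\|F_{q,x}\|_{\ell^1}, \qquad \Theta = \max_\psi\,\langle F,\psi\rangle.
\]
Here $\psi$ runs over the non-negative functions with $\E\psi^2 \leq 1$ that are combinations of characters $e(a\cdot x/q)$, with $q \leq Q^{v+1}$ composed of primes in $\cP$. Then
\[
\sum_{q\in\cQ}q^{-1/4}\sideset{}{^*}\sum_a|\wh F(a/q)|^2 \leq 2\Delta^{2-2/v}(Q^k\Theta)^{2/v}.
\]
\end{lemma}

\begin{proof}
For $q_1 \in \cQ$ let
\[
\cE(q_1,x_1) = \sum_{q \,:\, qq_1\in\cQ}q^{-1/4}\sideset{}{^*}\sum_a|\wh{F_{q_1,x_1}}(a/q)|^2.
\]
Choose $(q_1,x_1)$ maximizing $q_1^{-1/4}\cE(q_1,x_1)$, and write $F' = F_{q_1,x_1}$ and $\cE' = \cE(q_1,x_1)$. For any $G$ put $G_{[q]}(x) = \sum_a^*\wh G(a/q)e(-a\cdot x/q)$. The function $\psi = \sum_{qq_1\in\cQ}q^{-1/4}F'_{[q]}$ satisfies $\langle F',\psi\rangle = \cE'$.

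Let $q = q_0q'$. By M\"obius inversion, on the class $x_0 \bmod q_0$ the function $F'_{[q]}$ is a signed sum of the $2^{\omega(q_0)}$ functions $(F'_{b,x_0})_{[q']}$ with $b \mid q_0$. Each $F'_{b,x_0}$ is an average of functions $F_{q_0q_1,x}$. Since $(16v^2)^{\omega(q')} \leq q'^{1/4}$, the triangle inequality bounds the inner sum in Lemma~\ref{lem:hyper} by
\[
(64v^2)^{\omega(q_0)}q_0^{-1/2}\max_x\cE(q_0q_1,x) \leq (64v^2)^{\omega(q_0)}q_0^{-1/4}\cE' \leq q_0^{-1/8}\cE'.
\]
Therefore $\E\psi^{2v} \leq 2\cE'^v$. We apply H\"older's inequality, and then the definition of $\Theta$ to the function $q_1^k1_{x_1+q_1\Z^k}\psi^v$. This gives
\[
\cE' \leq \|F'\|_{\ell^1}^{1-1/v}\langle F',\psi^v\rangle^{1/v} \leq \|F'\|_{\ell^1}^{1-1/v}(Q^k\Theta)^{1/v}(2\cE')^{1/2}.
\]
The lemma follows, since its left side is $\cE(1,0) \leq q_1^{-1/4}\cE'$.
\end{proof}

We now fix
\[
\ell = 2L^2, \qquad v = 2R^2, \qquad W = \prod_{p\leq(8v)^{16}}p \leq e^{R^{33}},
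\]
and a regular radius $\rho_* \asymp \eta^2\rho_3$. Let $\Phi = Zg*\wt g$, so that $\wh\Phi = Z|\wh g|^2$ and $\cK_2(x_1,x_2) = \Phi(x_1-x_2)$. For $q_1 \leq Q$, let $\kappa_{q_1}$ be the uniform measure on the Bohr set with homomorphism $\theta$, modulus $Wq_1$, width $Q^{-2}$ and radius $\rho_*$.

\begin{corollary}\label{cor:level}
With $q$ running over the squarefree integers up to $Q$ coprime to $Wq_1$,
\[
\sum_q q^{-1/4}\sideset{}{^*}\sum_a\int\wh{\Phi^\ell}(\xi)\,|\wh{\kappa_{q_1}}(\xi-a/q)|^2\,d\xi \ll (2L)^{2\ell}.
\]
\end{corollary}

\begin{proof}
Let $B$ be the Bohr set in question, and take $n=\ell$ in the definition of $F_\by$. By~\eqref{eq:sift} the integral equals $\E_\by|\wh{F_\by\mu_B}(a/q)|^2$. We apply Lemma~\ref{lem:level} to each $F_\by\mu_B$, and we denote the corresponding quantities by $\Delta_\by$ and $\Theta_\by$.

Let $\psi_\by$ attain $\Theta_\by$. Its frequencies lie in a fixed set of size $Q^{O(v)} \leq Y$, and its coefficients are at most $1$. Its denominators are coprime to $Wq_1$, so its mean square on $\{x\in Wq_1\Z^k : |x_l| \leq Q^{-2}X_l\}$ is $O(1)$. As $B$ has density at least $e^{-O(R)}$ in this set, Lemma~\ref{lem:dense} gives $\E_\by\Theta_\by \leq e^{O(R)}$.

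Now fix $q$ and $x$, and let $B' \subset B_\eta$ be a regular Bohr set of modulus $qWq_1$, with width and radius comparable to those of $B_\eta$. Then
\[
\|(F_\by\mu_B)_{q,x}\|_{\ell^1} \leq \frac{q^k}{|B|}\sum_{x'\in B^+\cap(x+q\Z^k)}\E_{x''\in B'}F_\by(x'+x'').
\]
By Lemma~\ref{lem:equi} the sum has $O(|B|/q^k)$ terms. By~\eqref{eq:sift} and diagonal invariance, the $32$nd moment in $\by$ of each term is $\E_{\bx\in B'^{32}}\cK_{32}(\bx)^\ell$. This is at most $(2L)^{32\ell}$, by Proposition~\ref{prop:sift} with $\eps=1/L$ and Proposition~\ref{prop:model}(a). Hence
\[
\E_\by\Delta_\by^{32} \ll \sum_qq^{k-4}(2L)^{32\ell} \ll (2L)^{32\ell}.
\]
We conclude by H\"older's inequality in $\by$, noting that $(Q^ke^{O(R)})^{2/v} \ll 1$.
\end{proof}

\section{Assembling the estimates}\label{sec:pieces}

We first show that the frequencies outside the spectrum of one Bohr set contribute little.

\begin{proposition}\label{prop:tail}
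There is an admissible Bohr set $B$ such that
\[
Z\int_{|\wh{\mu_B}|<1/2}|\wh h|^2|\wh{h'}|^{2t-1} \ll 1/L.
\]
\end{proposition}

\begin{proof}
\emph{Choice of $B$.} Let $\eps = L^{-20}$ and $n = \ell/\eps$. Start with a regular Bohr set $B$ with homomorphism $\theta$, modulus $1$, width $\asymp Q^{-2}$ and radius $\asymp \rho_*$. For $q \leq Q$, let $B(q) \subset B_\eta$ be a regular Bohr set obtained by multiplying the modulus of $B$ by $Wq$ and dilating by a factor $\asymp \eta$. Apply Proposition~\ref{prop:sift} with $j=2$ to each $B(q)$. If one of the resulting sets $B'$ has $\|g*\mu_{B'}\|_2^2 > \|g*\mu_B\|_2^2+\eps$, replace $B$ by $B'$ and repeat.

By Proposition~\ref{prop:model}(a) this happens at most $L^{22}$ times. Over that many steps we append at most $L^{173}$ coordinates, shrink the width and radius by at most $e^{L^{173}}$, and reach a modulus at most $(WQ)^{L^{23}}$. So all the Bohr sets that occur are indeed admissible.

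For the final $B$ put $\cE = 1+\|g*\mu_B\|_2^2 \leq 2L^2$ and $V_q = \mu_{B(q)}*\mu_{B(q)}$. Then
\begin{equation}\label{eq:upper}
\langle(1+\Phi)^n,V_q\rangle^{1/n} \leq (1+O(\eps))\,\cE \qquad (q \leq Q).
\end{equation}

\emph{Unbalancing.} Let $\cU$ be the set of $\xi$ with $|\wh{\mu_B}(\xi)|<1/2$ and $|\wh{h'}(\xi)| \geq e^{-CR}$. The measures $h$ and $h'$ are at most $e^{O(R)}\nu^\lambda$ and $e^{O(R)}\nu^{\lambda'}$ respectively. So Lemma~\ref{lem:restr} shows that $Z|\cU| \leq e^{O(R)}$, and that for large $C$ the frequencies with $|\wh{h'}| < e^{-CR}$ contribute at most $1/L$ to our integral. Define
\[
\Phi_0 = \Phi*\mu_B*\mu_B, \qquad \wh{\Phi_1} = \tfrac12\,\wh\Phi\,1_\cU.
\]
The functions $\Phi_0$, $\Phi_1$ and $\Phi-\Phi_0-\Phi_1$ are real and positive definite, and $\Phi_1(0) \leq e^{O(R)}$. By~\eqref{eq:trunc} it suffices to prove that
\[
\mathcal I := \int\wh{\Phi_1}\,|\wh{h'}| \ll 1/L.
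\]

For $x \in B_{2\eta}$, the function $|\mu_B(\cdot+x)-\mu_B|$ is at most $|B|^{-1}1_{B_{1+3\eta}\setminus B_{1-3\eta}}*\mu_{B(1)}$. By regularity, Cauchy--Schwarz and Proposition~\ref{prop:model}(a), it follows that $|\Phi_0(x)-\Phi_0(0)| \ll D^2\eta L^2$. Hence $1+\Phi_0 \geq (1-\eps)\cE$ on the support of $V_q$. Expand $(1+\Phi)^n$ in terms of the three positive definite functions $1+\Phi_0$, $\Phi_1$ and $\Phi-\Phi_0-\Phi_1$. Every term has non-negative mean against $V_q$, and $\ell$ is even, so
\[
\langle(1+\Phi)^n,V_q\rangle \geq \binom n\ell\langle(1+\Phi_0)^{n-\ell}\Phi_1^\ell,V_q\rangle \geq \eps^{-\ell}\big((1-\eps)\cE\big)^{n-\ell}\langle\Phi_1^\ell,V_q\rangle.
\]
Comparing with~\eqref{eq:upper}, we obtain
\begin{equation}\label{eq:flat}
\int\wh{\Phi_1^\ell}\,\wh{V_q} = \langle\Phi_1^\ell,V_q\rangle \leq (C\eps\cE)^\ell \leq L^{-17\ell} \qquad (q \leq Q).
\end{equation}

\emph{The last variable.} We can write $\mathcal I = \langle h',\Pi\rangle$, where $\Pi$ is real and $|\wh\Pi| \leq \wh{\Phi_1}$. By H\"older's inequality, the bound $h' \leq 2e^L\nu_{i'}$ and the majorant property,
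\begin{equation}\label{eq:holder}
\mathcal I^\ell \leq C^\ell\langle\nu_{i'},\Pi^\ell\rangle \leq C^\ell\int\wh{\Phi_1^\ell}\,|\wh{\nu_{i'}}|.
\end{equation}
We have $\wh{\nu_{i'}}(\xi) = \sum_\chi c'_\chi\wh{\nu^{\lambda'}}(\xi+\chi\theta)$, where the coefficients $c'_\chi$ of $w_{i'}$ are $O(1)$. By irrationality at most one $\chi$ has $\xi+\chi\theta \in \fM(Q)$, and the other terms contribute $e^{O(R)}Q^{-c}$ in all.

Suppose that $\xi+\chi\theta = a/q+\zeta \in \fM(Q)$, so that the corresponding term is $O(q^{-1/2})$. Write $q = q_0q_1q_2$, where $q_1$ is the squarefull part of $q$, $q_0 \mid W$, and $q_2$ is squarefree and coprime to $Wq_1$. Our choice of width and radius makes $\zeta$ and $\chi\theta$ nearly trivial on $B(q_1q_2)$ and on the support of $\kappa_{q_1}$. Hence $\wh{V_{q_1q_2}}(\xi) \gg 1$, and $|\wh{\kappa_{q_1}}(\xi-a_2/q_2)| \gg 1$ for some reduced fraction $a_2/q_2$. We use the first fact when $q_2 \leq L^{16\ell}$ and the second otherwise. This shows that for every $\xi$,
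\begin{multline*}
|\wh{\nu_{i'}}(\xi)| \ll e^{O(R)}Q^{-c}+\sum_{q_1}q_1^{-1/2}\sum_{q_2\leq L^{16\ell}}\wh{V_{q_1q_2}}(\xi)\\
+L^{-4\ell}\sum_{q_1}q_1^{-1/2}\sum_{q_2}q_2^{-1/4}\sideset{}{^*}\sum_{a_2}|\wh{\kappa_{q_1}}(\xi-a_2/q_2)|^2,
\end{multline*}
where $q_1$ and $q_2$ are of the above types and $q_1q_2 \leq Q$. As $q_1$ is squarefull, $\sum q_1^{-1/2} \ll \log Q$.

Insert this bound in~\eqref{eq:holder}. For the three terms we use, respectively, the bound on $\Phi_1(0)$, the estimate~\eqref{eq:flat}, and Corollary~\ref{cor:level} together with $0 \leq \wh{\Phi_1^\ell} \leq \wh{\Phi^\ell}$. We find that
\[
\mathcal I^\ell \leq C^\ell\Big(e^{O(R\ell)}Q^{-c}+\big(L^{-\ell}+L^{-4\ell}(2L)^{2\ell}\big)\log Q\Big),
\]
and so $\mathcal I \ll 1/L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We first bound $T(\nu_1,\dots,\nu_s)$ from below, by expanding the weights into characters. The terms in which all the characters agree add up to
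\[
(w_1*\dots*w_s)(0)\cdot T(\nu^{\lambda_1},\dots,\nu^{\lambda_s}).
\]
The centres $\lambda_iz$ sum to zero, so the first factor is at least $\beta_1^{-2}\beta(\rho_1-s\rho_3) \gg \beta_1^{-1}$. The second is $\gg 1/X$ by Lemma~\ref{lem:count}. In each of the other terms, irrationality shows that at every frequency some factor is $O(Q_1^{-c})$. By Lemma~\ref{lem:restr}, these terms contribute at most $e^{O(R)}Q_1^{-c/2}/X$ in total. Thus
\begin{equation}\label{eq:mainterm}
\beta_1X\,T(\nu_1,\dots,\nu_s) \gg 1.
\end{equation}

Next we compare $\int\prod\wh{f_i}$ with $\int\prod\wh{\nu_i}$. Apply Proposition~\ref{prop:tail} to each of the $O(1)$ pairs $(h,h')$, and let $\Sigma$ be the union of the resulting sets $\{|\wh{\mu_B}| \geq 1/2\}$. All the measures have bounded mass and $s-2 \geq 2t-1$, so both integrands are $\ll \sum_{h,h'}|\wh h|^2|\wh{h'}|^{2t-1}$. The complement of $\Sigma$ therefore contributes $O(1/(L\beta_1X))$ to each integral.

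For each of our Bohr sets $B$, Lemma~\ref{lem:spread} gives $\|(f_i-\nu_i)*\mu_B\|_{\ell^1} \ll \eps_0$. Indeed $f_i*\mu_B$ and $\nu_i*\mu_B$ both have mass $1+O(\eps_0)$, and both lie below $(1+\eps_0)|B|^{-1}\nu_i*1_{B^+}$, which also has mass $1+O(\eps_0)$. In particular $|\wh{f_i}-\wh{\nu_i}| \ll \eps_0$ on $\Sigma$. By Proposition~\ref{prop:model}(a) and the inequality $\|F\|_2 \leq \|F\|_1^{1/3}\|F\|_4^{2/3}$, we also have
\[
\beta_1X\int_\Sigma|\wh h|^2|\wh{h'}|^{2t-2} \ll L^2, \qquad \beta_1X\int_\Sigma|\wh{f_i}-\wh{\nu_i}|^2|\wh{h'}|^{2t-2} \ll \eps_0^{2/3}L^2 \quad (i=1,2).
\]
Now telescope the difference of the two products on $\Sigma$. When the factor $\wh{f_i}-\wh{\nu_i}$ has $i \geq 3$, we use the supremum bound and the first estimate. When $i \leq 2$, we use Cauchy--Schwarz and both estimates. Altogether
\[
\beta_1X\,|T(f_1,\dots,f_s)-T(\nu_1,\dots,\nu_s)| \ll L^{-1}+\eps_0^{1/3}L^2 \ll L^{-1}.
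\]
By~\eqref{eq:mainterm}, $T(f_1,\dots,f_s) \gg 1/X$. This quantity counts certain solutions in $A$, each with weight at most $e^{O(R)}M^{-s}$. Since $M \geq Ne^{-R^{54}}$ and $X \ll N^t$, there are at least $N^{s-t}e^{-R^{55}}$ of them.
\end{proof}

\section{Final remarks}

The smallness of $c_0$ comes from the many polynomial losses in our choice of parameters. A more careful choice would improve it, but we do not see how to reach Behrend's exponent $1/2$, which to our knowledge is open even for a single linear equation.

The condition $s \geq 2t+1$ is the limit of the method. Two groups of $t$ variables are needed to form the function $\Phi$, and one more variable is needed to test it. We therefore prove nothing about~\eqref{eq:single} for $s \leq 4$, or about~\eqref{eq:system} for $s \leq 6$. For the coefficients $(1,-3,3,-1)$ the non-trivial solutions of~\eqref{eq:system} are exactly the four-term progressions, so the latter range contains a problem that is not governed by linear Fourier analysis.

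\end{document}
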